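\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\pt}{\partial_t}
\newcommand{\rrho}{\sqrt{\rho}}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\title[Regularity and vacuum for the QNS equations]{Regularity of Finite Energy Weak Solutions of Quantum Navier-Stokes Equations and Formation of Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
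We study the Quantum Navier-Stokes system on the torus with large data, without assuming that the viscosity $\nu$ and the dispersive coefficient $\kappa$ are equal. We prove that vacuum is the only possible singularity. This holds in two dimensions for all $\nu,\kappa>0$ and $\g>1$, and in three dimensions for $\nu/3<\kappa<3\nu$ and $1<\g\le3$. More precisely, if the data have a moment of order $p>d$, then every weak solution in the Bresch-Desjardins class has a continuous density and is smooth wherever the density is positive. It is unique until vacuum appears, and it has no vacuum after a finite time. The energy equality holds for all $\nu,\kappa>0$. We also prove that the singularity does occur: when $\kappa/\nu$ is large, there are smooth solutions with positive density which form a vacuum in finite time, with unbounded velocity.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Quantum Navier-Stokes (QNS) system on $(0,\infty)\times\T^d$, $d=2,3$,
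\begin{equation}\label{eq:qns}
\begin{aligned}
&\pt\rho+\dive(\rho u)=0,\\
&\pt(\rho u)+\dive(\rho u\otimes u)+\nabla\rho^{\g}-2\nu\dive(\rho Du)-2\kappa^2\rho\nabla\left(\frac{\Delta\rrho}{\rrho}\right)=0,
\end{aligned}
\end{equation}
with the initial conditions
\begin{equation}\label{eq:id}
\rho(0,x)=\rho^0(x),\qquad(\rho u)(0,x)=\rho^0(x)u^0(x).
\end{equation}
Here $\rho\ge0$ is the density, $u$ is the velocity and $\g>1$. The constants $\nu>0$ and $\kappa>0$ measure viscosity and dispersion. System \eqref{eq:qns} is the Navier-Stokes-Korteweg system with viscosity proportional to $\rho$ and capillarity $\kappa^2/\rho$. It was derived from a kinetic model in \cite{BM}.

The existence theory for weak solutions is well developed. J\"ungel \cite{J} obtained global solutions with test functions that vanish on the vacuum. Antonelli and Spirito \cite{AS} proved global existence in the usual distributional sense, for $\kappa<\nu$ and $\g>1$ when $d=2$, and for $\kappa^2<\nu^2<\frac98\kappa^2$ and $1<\g<3$ when $d=3$. Lacroix-Violet and Vasseur \cite{LV} removed these restrictions, and the whole space is treated in \cite{AHS}. These results give no regularity beyond the energy and the Bresch-Desjardins (BD) entropy \cite{BD}, and no uniqueness. The validity of the energy inequality for an arbitrary weak solution is discussed as an open question in \cite{AHM}.

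Smooth solutions with large data are known in one dimension, for $\kappa=\nu$ \cite{J3} and for $\kappa<\nu$ \cite{CZ}. In several dimensions there has been much recent progress in the case $\kappa=\nu$, where the effective velocity $u+\nu\nabla\log\rho$ solves a diagonal parabolic equation. After the work of Haspot \cite{H}, Huang, Meng and Zhang \cite{HMZ} proved global existence of strong solutions on the torus. Their result was extended to the whole space in \cite{HGL,GHL}. In three dimensions the range of $\g$ was enlarged in \cite{HM}, then to $\g<3$ in bounded domains by Li, L\"u and Zhou \cite{LLZ}, and to $\g\le3$ for the system with Poisson coupling by Huang and Zhou \cite{HZ}. Unequal coefficients are allowed in \cite{GHMZ}, but for viscosities $\rho^\alpha$ with $\alpha<1$, which excludes \eqref{eq:qns}. For small $\alpha$, implosions are constructed in \cite{HG}. A result of Huang and Li on vacuum formation at a boundary, for $\alpha>1$ and without capillarity, is described in \cite{GHL}. We know of no large data regularity result for \eqref{eq:qns} with $d\ge2$ and $\kappa\ne\nu$, and of no example of a singularity.

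These works suggest a question: do smooth data with positive density produce a global smooth solution for all $\nu,\kappa>0$? We show that the answer is negative, and we identify the obstruction.

First, the only possible singularity is vacuum (Theorems \ref{teo:2d} and \ref{teo:3d}). This is proved for all parameters when $d=2$, and for $\nu/3<\kappa<3\nu$, $1<\g\le3$ when $d=3$. Both ranges contain those of \cite{AS}. The statement applies to every weak solution with the BD regularity, however it was constructed. Second, a vacuum can form in finite time when $\kappa/\nu$ is large (Theorem \ref{teo:vacuum}).

The main difficulty in the first part is to perform nonlinear estimates directly on a weak solution. We prove an exact chain rule for functions of the pair $(u,\nabla\log\rho)$. Renormalization in the velocity comes from \cite{VY,LV}. There it is carried out on a system with drag terms, and in \cite{LV} it survives in the limit up to an error measure of unknown sign. Here no drag is needed and there is no error. The chain rule gives the energy equality and propagates a moment of order $p>d$ of the pair. Such a moment is subcritical, and it controls the oscillation of $\rho^{1/p}$.

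Several other ingredients have precedents. The pair is a variant of the augmented unknown of \cite{BGL}. Moments of an effective velocity are estimated in \cite{MV,AS}. The angle condition which fixes the range of $p$ is of the type studied in \cite{CM}. The use of $\int\|\rho\|_\infty^{\g-1}dt$ to control the pressure is taken from \cite{HZ}, see also \cite{LLZ}.

For the second part we start from a quadratic polynomial solution of the free Schr\"odinger equation, which has density $x^4+4t^2$. We deform it into a self-similar solution of the viscous pressureless system. We then restore the pressure and the periodicity by an argument of stability in finite codimension, in the spirit of \cite{BK}.

In Section \ref{sec:defs} we state the results. Section \ref{sec:eff} contains the effective velocity formulation and the chain rule, and Section \ref{sec:apriori} the resulting estimates. The regularity theorems are proved in Section \ref{sec:proof}, and the singular solution is constructed in Section \ref{sec:vacuum}.

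\section{Notations, Definitions and Main Results}\label{sec:defs}

\subsection{Notations}
We take $\T^d=(\R/2\pi\mathbb Z)^d$ and write $\|\cdot\|_q$ for the norm of $L^q(\T^d)$. The symbol $L^r_tL^q_x$ stands for $L^r(0,T;L^q(\T^d))$ for every finite $T$, and similarly for other spaces. Our conventions are $(\nabla u)_{ij}=\partial_ju_i$, $(a\otimes b)_{ij}=a_ib_j$, $(\dive A)_i=\partial_jA_{ij}$ and $Du=(\nabla u+(\nabla u)^T)/2$. The Euclidean product of matrices is $A:B$. We write $f\asymp g$ if $f/g$ lies between two positive constants. The mean of $\rho^0$ is $\bar\rho$.

\subsection{Weak Solutions}
The energy is
\begin{equation*}
E(t)=\int\frac12\rho|u|^2+\frac{\rho^\g}{\g-1}+2\kappa^2|\nabla\rrho|^2 .
\end{equation*}
The data are said to have finite energy if $\rho^0\ge0$, $\bar\rho>0$, $\sqrt{\rho^0}\in H^1$, $\rho^0\in L^\g$ and $\sqrt{\rho^0}u^0\in L^2$. The dispersive term is understood through the identity
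\begin{equation}\label{eq:quantum}
2\rho\nabla\left(\frac{\Delta\rrho}{\rrho}\right)=\dive\left(\nabla^2\rho-4\nabla\rrho\otimes\nabla\rrho\right).
\end{equation}

\begin{definition}\label{def:ws}
A pair $(\rho,u)$ on $(0,\infty)\times\T^d$, with $\rho\ge0$ and $u=0$ on $\{\rho=0\}$, is a weak solution of \eqref{eq:qns}-\eqref{eq:id} if the following hold.
\begin{enumerate}
\item Integrability:
\begin{equation*}
\rrho\in L^\infty_tH^1_x\cap L^2_tH^2_x,\quad\rho^{1/4}\in L^4_tW^{1,4}_x,\quad\rho\in L^\infty_tL^\g_x,\quad\rrho u\in L^\infty_tL^2_x.
\end{equation*}
\item There is $\mathcal T\in L^2_tL^2_x$ such that $\nabla(\rho u)=\rrho\,\mathcal T+2\rrho u\otimes\nabla\rrho$.
\item Equations \eqref{eq:qns}-\eqref{eq:id} hold against test functions in $C_c^\infty([0,\infty)\times\T^d)$, with \eqref{eq:quantum} and with $2\rho Du=\rrho(\mathcal T+\mathcal T^T)$.
\end{enumerate}
\end{definition}

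Conditions (1) and (2) are the bounds provided by the energy and the BD entropy. No energy inequality is assumed. We will use the following existence theorem.

\begin{theorem}[Lacroix-Violet and Vasseur \cite{LV}]\label{teo:LV}
Let $d=2,3$, $\nu,\kappa>0$ and $\g>1$. For all finite energy data there is a weak solution in the sense of Definition \ref{def:ws}.
\end{theorem}

\subsection{Main results}
Except in Theorem \ref{teo:vacuum} and Section \ref{sec:vacuum}, we assume that
\begin{equation}\label{eq:gamma}
\g>1\ \text{ if }d=2,\qquad 1<\g\le3\ \text{ if }d=3.
\end{equation}

\begin{theorem}\label{teo:energy}
Let $\nu,\kappa>0$ and assume \eqref{eq:gamma}. Every weak solution with finite energy data satisfies
\begin{equation*}
E(t)+2\nu\int_0^t\!\!\int_{\{\rho>0\}}\rho|Du|^2=E(0)\qquad\text{for a.e. }t>0.
\end{equation*}
\end{theorem}

For the regularity theorems we assume that $\bar\rho>0$ and that
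\begin{equation}\label{eq:data}
(\rho^0)^{1/p}\in W^{1,p}(\T^d),\qquad(\rho^0)^{1/p}u^0\in L^p(\T^d)\qquad\text{for some }p>d.
\end{equation}
Such data have finite energy and may contain vacuum. When $d=2$ they include all the data of \cite{AS}. When $d=3$ we need $p>3$, whereas $p>2$ is enough for the existence result of \cite{AS}.

\begin{theorem}\label{teo:2d}
Let $d=2$, $\nu,\kappa>0$ and $\g>1$, and assume \eqref{eq:data}. Then a global weak solution exists, and every weak solution has the following properties.
\begin{enumerate}
\item[(i)] $\rho$ is H\"older continuous on $[0,T]\times\T^d$ for every $T<\infty$.
\item[(ii)] $(\rho,u)$ is $C^\infty$ on the open set $\{(t,x):t>0,\ \rho(t,x)>0\}$.
\item[(iii)] $\rho(t)\to\bar\rho$ uniformly as $t\to\infty$. In particular, after a finite time there is no vacuum and the solution is smooth.
\item[(iv)] If $\min\rho^0>0$, then the first vacuum time $T_0=\inf\{t:\min\rho(t)=0\}\in(0,\infty]$ is the same for all weak solutions, and they all coincide on $[0,T_0)$.
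\item[(v)] If $\min\rho^0>0$ and $\kappa=\nu$, then $T_0=\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{teo:3d}
Let $d=3$, $\nu/3<\kappa<3\nu$ and $1<\g\le3$, and assume \eqref{eq:data}. Then a global weak solution exists, and every weak solution satisfies {\rm(i)--(v)}.
\end{theorem}

For $\kappa=\nu$ and $\g>1$, these theorems recover the known global strong solutions on the torus, now from the rough data \eqref{eq:data} and with uniqueness among weak solutions. Property (iii) has a one-dimensional precedent for the compressible Navier-Stokes equations in \cite{LLX}. The next theorem shows that (v) does not extend to all $\kappa$.

\begin{theorem}\label{teo:vacuum}
There is an absolute constant $K_0$ with the following property. Let $d\in\{1,2,3\}$, $\nu>0$, $\kappa\ge K_0\nu$ and $\g>1$. Then there are $T_0\in(0,\infty)$ and a $C^\infty$ solution of \eqref{eq:qns} on $[0,T_0)\times\T^d$, depending only on $(t,x_1)$ and with positive bounded density, such that
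\begin{equation*}
\rho(t,0)\asymp(T_0-t)^{\alpha},\qquad\|u(t)\|_\infty\asymp(T_0-t)^{-1/2}\qquad\text{as }t\uparrow T_0.
\end{equation*}
Here $\alpha>1$ and $\alpha=2+O(\nu/\kappa)$.
\end{theorem}

By Lemma \ref{lem:unique} below, these data have no global classical solution with positive density. When $d=2$, every weak solution with these data has a vacuum on the line $x_1=0$ at time $T_0$. Thus the vacuum set cannot be included in (ii).

Some questions remain open. We do not decide whether vacuum can form when $\kappa<\nu$ and $d\ge2$, or when $\nu<\kappa<K_0\nu$. We do not prove uniqueness after $T_0$, nor regularity in three dimensions outside the range of Theorem \ref{teo:3d}. The constant $K_0$ is not computed, so we do not know whether Theorems \ref{teo:3d} and \ref{teo:vacuum} have parameters in common.

\section{The Effective Velocity Formulation}\label{sec:eff}

In this section $(\rho,u)$ is a weak solution with finite energy data, and \eqref{eq:gamma} holds. Constants may depend on the norms in Definition \ref{def:ws}.

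\subsection{The effective system}
For a.e. $t$, Morrey's inequality gives
\begin{equation}\label{eq:morrey}
|\rrho(t,x)-\rrho(t,y)|\le C\|\rrho(t)\|_{H^2}|x-y|^{1/2}.
\end{equation}
Hence $O_t=\{\rho(t)>0\}$ is open. On $O_t$ we set $v=\nabla\log\rho$. Both $u$ and $v$ belong to $H^1_{loc}(O_t)$, and
\begin{equation*}
\rrho\,\nabla u=\mathcal T,\qquad\rrho\,\nabla v=2\nabla^2\rrho-8\nabla\rho^{1/4}\otimes\nabla\rho^{1/4}\qquad\text{on }O_t.
\end{equation*}
We extend $v$, $\nabla u$ and $\nabla v$ by zero. The gradient of a Sobolev function vanishes a.e. on its zero set, so the identities
\begin{equation}\label{eq:products}
\nabla\rho=\rho v,\qquad\nabla(\rho u)=\rho\nabla u+\rho u\otimes v,\qquad\nabla(\rho v)=\rho\nabla v+\rho v\otimes v
\end{equation}
hold on the whole torus. In particular, the right side of \eqref{eq:quantum} is $\dive(\rho\nabla v)$.

\begin{lemma}\label{lem:density}
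For a.e. $t$,
\begin{equation*}
\|\nabla\rho^{1/4}\|_4^4\le C\int\rho|\nabla v|^2,\qquad\|\rho\|_\infty^{\g-1}\le C'\left(1+\|\nabla\rho^{1/4}\|_4^4\right),
\end{equation*}
where $C$ is absolute and $C'$ depends only on $\g$ and on a bound for $\|\rrho\|_{H^1}$. In particular $\|\rho\|_\infty^{\g-1}\in L^1_t$.
\end{lemma}

\begin{proof}
The first estimate is known for positive densities \cite{J}. In general, for $\eta>0$, we integrate $\dive((\rho-\eta)_+|v|^2v)$ over $\T^d$ and find
\begin{equation*}
\int_{\{\rho>\eta\}}\rho|v|^4\le(2+\sqrt d)\int_{\{\rho>\eta\}}\rho|v|^2|\nabla v|.
\end{equation*}
We apply the Cauchy-Schwarz inequality and let $\eta\to0$.

For the second estimate let $g=\rho^{1/4}$. If $d=3$, then $\|g\|_{12}^2\le C\|\rrho\|_{H^1}$ and $\|g\|_\infty^2\le C\|g\|_{12}\|g\|_{W^{1,4}}$. So $\|\rho\|_\infty^2\le C'\|g\|_{W^{1,4}}^4$, and $\g-1\le2$. If $d=2$, then $\|g\|_r^2\le C_r\|\rrho\|_{H^1}$ for every finite $r$, and $\|g\|_\infty\le C_r\|g\|_r^{1-\theta}\|g\|_{W^{1,4}}^\theta$ with $\theta=4/(r+4)$. We choose $r$ so that $\theta(\g-1)\le1$.
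\end{proof}

Let $\ell=\sqrt{|\kappa^2-\nu^2|}$ if $\kappa\ne\nu$, and $\ell=\nu/2$ if $\kappa=\nu$. We define
\begin{equation*}
w=u+\nu v,\qquad U=(w,\ell v)\in\R^{2d},\qquad M=\rho U,\qquad f=(-\g\rho^{\g-1}v,0).
\end{equation*}
Both $u$ and $v$ are linear functions of $U$. A $2d\times d$ matrix is written as a pair $G=(G_1,G_2)$ of square matrices, and we set
\begin{equation*}
\A G=\nu G+\left(\frac{\kappa^2-\nu^2}{\ell}\,G_2,\ -\ell\,G_1^T\right).
\end{equation*}

\begin{lemma}\label{lem:system}
In the sense of distributions, with $M(0)=\rho^0U^0$,
\begin{equation}\label{eq:U}
\pt M+\dive(M\otimes u)=\dive(\rho\,\A\nabla U)+\rho f.
\end{equation}
Moreover $\rrho\,U\in L^\infty_tL^2_x$, $\rrho\,\nabla U\in L^2_tL^2_x$, $\rho f\in L^1_tL^1_x$ and
\begin{equation}\label{eq:bounds}
\pt\rho,\ \rho\nabla U,\ \nabla M\in L^2_tL^{3/2}_x,\qquad M,\ \nabla\rho\in L^2_tL^3_x.
\end{equation}
\end{lemma}

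\begin{proof}
Differentiating the continuity equation and using \eqref{eq:products}, we get
\begin{equation*}
\pt(\rho v)+\dive(\rho v\otimes u)=-\dive(\rho(\nabla u)^T).
\end{equation*}
Since $\nabla v$ is symmetric, $(\nabla u)^T=(\nabla w)^T-\nu\nabla v$. This gives the second component of \eqref{eq:U}. To obtain the first, add $\nu$ times the last equation to the momentum equation. The resulting stress is $\rho(\nu\nabla u+\kappa^2\nabla v)=\rho(\nu\nabla w+(\kappa^2-\nu^2)\nabla v)$.

The bound on $\rho f$ follows from Lemma \ref{lem:density}. Finally, $\nabla M=\rrho\,(\rrho\,\nabla U)+2\rrho\,U\otimes\nabla\rrho$, with $\rrho\in L^\infty_tL^6_x$ and $\nabla\rrho\in L^2_tL^6_x$. Together with $W^{1,3/2}\subset L^3$ and $\pt\rho=-\dive(\rho u)$, this proves \eqref{eq:bounds}.
\end{proof}

The relevant property of $\A$ is a bound on the angle between $G$ and $\A G$. Put
\begin{equation*}
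\sigma=\min\left\{\frac\kappa\nu,\frac\nu\kappa,\frac12\right\},\qquad p_*=\frac2{1-\sigma}\in(2,4].
\end{equation*}
Note that $p_*>3$ exactly when $\nu/3<\kappa<3\nu$.

\begin{lemma}\label{lem:angle}
Let $G=(G_1,G_2)$ with $G_2$ symmetric. Then $\A G:G\ge c|G|^2$, with $c=c(\nu,\kappa)>0$. If $\Pi$ is an orthogonal projection of $\R^{2d}$ and $0\le s\le p_*-2$, then
\begin{equation*}
\A G:(G+s\Pi G)\ge0.
\end{equation*}
\end{lemma}

\begin{proof}
Let $G\neq0$ and $R=\A G-\nu G$. If $\kappa>\nu$, then $R=\ell(G_2,-G_1^T)$ is orthogonal to $G$ and has norm $\ell|G|$. So $\A G:G=\nu|G|^2$ and $|\A G|=\kappa|G|$. If $\kappa\le\nu$, then $|R|\le\ell|G|$ with $\ell<\nu$. So $\A G:G\ge(\nu-\ell)|G|^2$, and the sine of the angle between $\A G$ and $G$ is at most $\ell/\nu$. In every case this angle is at most $\arccos\sigma$.

Let $x=|\Pi G|$ and $y=|G-\Pi G|$. The angle between $G$ and $G+s\Pi G$ is acute, and by the Cauchy-Schwarz inequality its sine is
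\begin{equation*}
\frac{sxy}{\sqrt{x^2+y^2}\sqrt{y^2+(1+s)^2x^2}}\le\frac s{s+2}\le1-\frac2{p_*}=\sigma.
\end{equation*}
The two angles add up to at most $\pi/2$.
\end{proof}

\subsection{The chain rule}
We first divide \eqref{eq:U} by $\rho$ away from the vacuum. This requires an argument, because $M\otimes u$ is only known to lie in $L^\infty_tL^1_x$.

\begin{lemma}\label{lem:V}
Let $\phi\in C_c^\infty(0,\infty)$ and $V=\phi(\rho)U$. Then $V\in L^\infty_tL^2_x\cap L^2_tL^3_x$ and
\begin{equation}\label{eq:V}
\pt V=\dive J+g,\qquad V(0)=V^0:=\phi(\rho^0)U^0,
\end{equation}
where $J=\phi(\rho)\A\nabla U\in L^2_tL^2_x$ and $g\in L^1_tL^1_x$. On the set where $\phi(\rho)=1$ and $\phi'(\rho)=0$,
\begin{equation}\label{eq:g}
g=-(\nabla U)u+(\A\nabla U)v+f.
\end{equation}
\end{lemma}

\begin{proof}
Let $b(r)=\phi(r)/r$, so that $V=b(\rho)M$. The bounds on $V$ and $J$ follow from Lemma \ref{lem:system}. A subscript $\e$ denotes spatial convolution with a standard nonnegative mollifier supported in $B_\e$. We have
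\begin{equation}\label{eq:moll}
\begin{aligned}
\pt\big(b(\rho_\e)M_\e\big)={}&b'(\rho_\e)(\pt\rho)_\e M_\e+\dive\big(b(\rho_\e)(\rho\A\nabla U)_\e\big)-b'(\rho_\e)(\rho\A\nabla U)_\e\nabla\rho_\e\\
&+b(\rho_\e)(\rho f)_\e-b(\rho_\e)\dive(M\otimes u)_\e,
\end{aligned}
\end{equation}
with initial value $b(\rho^0_\e)M^0_\e$. By \eqref{eq:bounds}, all terms except the last converge in the weak formulation as $\e\to0$.

To treat the last term, fix a test function $\psi$ and set
\begin{equation*}
I_\e(t)=\int b(\rho_\e)\,\psi\cdot\dive(M\otimes u)_\e\,dx,\qquad N(t)=1+\|\rrho\|_{H^2}+\|\rrho\,\nabla U\|_2+\|M\|_3 .
\end{equation*}
Then $N\in L^2_t$. On $O_t$ the distribution $\dive(M\otimes u)$ is the function
\begin{equation*}
H=\rho(\nabla U)u+\rho U(\dive u+u\cdot v).
\end{equation*}
Choose $0<k<K$ with $\operatorname{supp}b\subset[4k^2,K^2]$, and let $S_t=\{k\le\rrho(t)\le K+k\}$. By H\"older's inequality,
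\begin{equation*}
\int_{S_t}|H|\le C\|\rrho\,U\|_2\left(\|\rrho\,\nabla U\|_2+\|M\|_3\|\nabla\rrho\|_6\right)\le CN^2.
\end{equation*}
By \eqref{eq:morrey}, there is $c_0>0$ such that $\rrho$ oscillates by at most $k$ on balls of radius $\e$ whenever $\e^{1/2}N(t)\le c_0$. We distinguish two cases.

Suppose that $\e^{1/2}N(t)\le c_0$. If $b(\rho_\e(x))\ne0$, then $B_\e(x)\subset S_t$. Therefore
\begin{equation*}
I_\e(t)=\int b(\rho_\e)\,\psi\cdot(\mathbf 1_{S_t}H)_\e\,dx.
\end{equation*}
This is bounded by $CN(t)^2$, and for a.e. fixed $t$ it converges to $\int b(\rho)\psi\cdot H$.

Suppose instead that $\e^{1/2}N(t)>c_0$. Since $d\le3$,
\begin{equation*}
|\nabla\rho_\e|\le2\rho_\e^{1/2}\big((|\nabla\rrho|^2)_\e\big)^{1/2}\le C\rho_\e^{1/2}\e^{-1/2}\|\nabla\rrho\|_6\le C\rho_\e^{1/2}N^2.
\end{equation*}
Hence $\|\nabla b(\rho_\e)\|_\infty\le CN^2$. An integration by parts gives $|I_\e(t)|\le C\|M\otimes u\|_1N^2\le CN^2$.

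Dominated convergence in time now applies to $I_\e$. We obtain \eqref{eq:V} with
\begin{equation*}
g=b'(\rho)\,\pt\rho\,M-b'(\rho)\rho(\A\nabla U)\nabla\rho+b(\rho)\rho f-b(\rho)H .
\end{equation*}
Since $\pt\rho=-\rho(\dive u+u\cdot v)$, this reduces to \eqref{eq:g} where $b=1/\rho$ and $b'=-1/\rho^2$.
\end{proof}

\begin{proposition}\label{prop:chain}
Let $\Phi\in C^2(\R^{2d})$ have a bounded Hessian. Then, for a.e. $t>0$,
\begin{equation}\label{eq:chain}
\int\rho\Phi(U)(t)+\int_0^t\!\!\int\rho\,\A\nabla U:\nabla^2\Phi(U)\nabla U=\int\rho^0\Phi(U^0)+\int_0^t\!\!\int\rho f\cdot\nabla\Phi(U).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} Assume first that $\Phi$ is also convex and Lipschitz. We use time differences and convexity, as in \cite{AL}. Let $0\le\beta\in C_c^\infty(0,\infty)$ and $0\le\chi\in C_c^\infty([0,\infty))$, and put $\zeta=\chi(t)\beta(\rho)$. Apply Lemma \ref{lem:V} with $\phi=1$ in a neighborhood of $\operatorname{supp}\beta$. The function
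\begin{equation*}
Z=\zeta\nabla\Phi(V)=\zeta\nabla\Phi(U)
\end{equation*}
is bounded and belongs to $L^2_tH^1_x$.

Set $V=V^0$ and $J=g=0$ for $t<0$. For $h\ne0$, let $J^h$ and $g^h$ be the averages of $J$ and $g$ over the time interval between $t$ and $t+h$. Then $(V(t+h)-V(t))/h=\dive J^h+g^h$, and we may test this identity with $Z(t)$. Define
\begin{equation*}
L_h=\int_0^\infty\!\!\!\int\zeta\,\frac{\Phi(V(t+h))-\Phi(V(t))}h,\qquad R_h=\int_0^\infty\!\!\!\int g^h\cdot Z-J^h:\nabla Z.
\end{equation*}
By convexity, $L_h\ge R_h$ for $h>0$ and $L_h\le R_h$ for $h<0$. As $h\to0$, $R_h$ tends to $R=\iint g\cdot Z-J:\nabla Z$.

In $L_h$ we move the time difference onto $\zeta$. Recall that $\pt\zeta\in L^2_tL^{3/2}_x$, that $\Phi(V)\in L^2_tL^3_x$, and that $\zeta(t)\to\zeta(0)$ in $L^2$ as $t\to0$. With $\Lambda=-\iint\pt\zeta\,\Phi(V)$ we get
\begin{align*}
L_h&=\Lambda-\int\zeta(0)\Phi(V^0)+o(1)&&\text{as }h\uparrow0,\\
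L_h&=\Lambda-\frac1h\int_0^h\!\!\int\zeta\Phi(V)+o(1)&&\text{as }h\downarrow0.
\end{align*}
By \eqref{eq:V}, $V(t)\rightharpoonup V^0$ in $L^2$ as $t\to0$. Since $\Phi(V)\ge\Phi(V^0)+\nabla\Phi(V^0)\cdot(V-V^0)$, the lower limit of $h^{-1}\int_0^h\!\int\zeta\Phi(V)$ is at least $\int\zeta(0)\Phi(V^0)$. The two signs of $h$ therefore give
\begin{equation*}
\Lambda-\int\zeta(0)\Phi(V^0)=R.
\end{equation*}

We now insert \eqref{eq:g} and $\pt\rho=-\rho\dive u-u\cdot\nabla\rho$. For a.e. $t$ the function $\beta(\rho)$ has compact support in $O_t$, so
\begin{equation*}
-\int\beta(\rho)\nabla\Phi(U)\cdot(\nabla U)u=\int\Phi(U)\big(\beta(\rho)\dive u+\beta'(\rho)u\cdot\nabla\rho\big).
\end{equation*}
The terms containing $u\cdot\nabla\rho$ cancel, and we arrive at
\begin{equation}\label{eq:local}
\begin{aligned}
&-\iint\chi'\beta(\rho)\Phi(U)-\chi(0)\int\beta(\rho^0)\Phi(U^0)\\
&\quad=\iint\chi\beta(\rho)\big(f\cdot\nabla\Phi(U)-\A\nabla U:\nabla^2\Phi(U)\nabla U\big)\\
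&\qquad+\iint\chi\big(\beta(\rho)-\rho\beta'(\rho)\big)\big(\Phi(U)\dive u+\nabla\Phi(U)\cdot(\A\nabla U)v\big).
\end{aligned}
\end{equation}

\emph{Step 2.} Identity \eqref{eq:local} is linear in $\Phi$. If $\Phi\in C_c^2(\R^{2d})$, then $\Phi+K\sqrt{1+|U|^2}$ is convex and Lipschitz for $K$ large. Hence \eqref{eq:local} holds for all $\Phi\in C_c^2(\R^{2d})$. Take $\beta(r)=r\vartheta(n^{-1}\log r)$, where $\vartheta\ge0$ is a cutoff equal to $1$ near the origin. Then $|\beta-\rho\beta'|\le C\rho/n$, and the last integral in \eqref{eq:local} is at most $Cn^{-1}\iint\chi\rho|\nabla U|(1+|v|)$. Letting $n\to\infty$ gives \eqref{eq:chain} for $\Phi\in C_c^2$.

For a general $\Phi$ we apply this to $\Phi_n(U)=\vartheta(|U|/n)\Phi(U)$. Uniformly in $n$, we have $|\Phi_n|\le C(1+|U|^2)$, $|\nabla\Phi_n|\le C(1+|U|)$ and $|\nabla^2\Phi_n|\le C$. Moreover,
\begin{equation*}
\rho|f|(1+|U|)\le C\|\rho\|_\infty^{\g-1}\rho(1+|U|^2),
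\end{equation*}
which is integrable by Lemma \ref{lem:density}. We conclude by dominated convergence.
\end{proof}

\section{A priori Estimates}\label{sec:apriori}

We keep the assumptions of Section \ref{sec:eff}. The quadratic choices of $\Phi$ give the energy equality and bounds which are uniform in time.

\begin{proposition}\label{prop:energy}
The equality in Theorem \ref{teo:energy} holds. Moreover,
\begin{equation}\label{eq:global}
\operatorname*{ess\,sup}_{t>0}\int\rho|U|^2+\int_0^\infty\!\!\!\int\rho|\nabla U|^2+\sup_{s\ge0}\int_s^{s+2}\|\rho\|_\infty^{\g-1}dt<\infty.
\end{equation}
\end{proposition}

\begin{proof}
Let $\vartheta_n\in C_c(0,\infty)$ increase from $0$ to $1$ as $n\to\infty$. Define $B_n$ by $B_n''(r)=\g r^{\g-2}\vartheta_n(r)$ and $B_n(0)=B_n'(0)=0$. By \eqref{eq:bounds},
\begin{equation*}
\frac d{dt}\int B_n(\rho)=\int\vartheta_n(\rho)\,u\cdot\nabla\rho^\g.
\end{equation*}
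Since $u\cdot\nabla\rho^\g\in L^1_tL^1_x$, in the limit we get
\begin{equation}\label{eq:internal}
\int\frac{\rho^\g(t)}{\g-1}-\int\frac{(\rho^0)^\g}{\g-1}=\int_0^t\!\!\int u\cdot\nabla\rho^\g.
\end{equation}
Take $\Phi=\frac12(|u|^2+\kappa^2|v|^2)$, viewed as a function of $U$. Then $\rho f\cdot\nabla\Phi=-u\cdot\nabla\rho^\g$ and
\begin{equation*}
\A\nabla U:\nabla^2\Phi\,\nabla U=(2\nu Du+\kappa^2\nabla v):\nabla u-\kappa^2(\nabla u)^T:\nabla v=2\nu|Du|^2.
\end{equation*}
The sum of \eqref{eq:chain} and \eqref{eq:internal} is the energy equality.

Next take $\Phi=\frac12|U|^2$. Then $\rho f\cdot\nabla\Phi=-u\cdot\nabla\rho^\g-\nu\g\rho^\g|v|^2$. Using \eqref{eq:internal} and the first part of Lemma \ref{lem:angle}, we bound the first two terms of \eqref{eq:global}. Since mass is conserved, the third is then bounded by Lemma \ref{lem:density}.
\end{proof}

Momentum is also conserved and $\int\rho v=0$. Hence the mean $\bar U=\int\rho U/\int\rho$ is constant in time, and its last $d$ components vanish.

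\begin{proposition}\label{prop:moment}
Let $2<p\le p_*$ and
\begin{equation*}
Y(t)=\int\rho\left((1+|U-\bar U|^2)^{p/2}-1\right).
\end{equation*}
There is a null set $\mathcal N\subset(0,\infty)$ such that, for $0\le s<t$ outside $\mathcal N$,
\begin{equation}\label{eq:moment}
Y(t)\le Y(s)\exp\left(\frac{p\g}\ell\int_s^t\|\rho\|_\infty^{\g-1}\right).
\end{equation}
\end{proposition}

\begin{proof}
Let $r=|U-\bar U|$ and $\Phi(U)=F_n(r)$, where $F_n(0)=0$ and
\begin{equation*}
F_n'(r)=p\,r\left(\frac{1+r^2}{1+r^2/n}\right)^{\frac{p-2}2}.
\end{equation*}
This function $\Phi$ is smooth and has a bounded Hessian. If $\Pi$ is the projection onto the direction of $U-\bar U$, then
\begin{equation*}
\nabla^2\Phi=\frac{F_n'(r)}r\big(I+s_n(r)\Pi\big),\qquad s_n(r)=(p-2)\left(\frac{r^2}{1+r^2}-\frac{r^2}{n+r^2}\right)\in[0,p-2].
\end{equation*}
By Lemma \ref{lem:angle}, the second term of \eqref{eq:chain} has a nonnegative integrand. Also $(rF_n')'=(2+s_n)F_n'\le pF_n'$, so that $rF_n'\le pF_n$. Since $\ell|v|\le r$,
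\begin{equation*}
|f\cdot\nabla\Phi(U)|\le\frac{p\g}\ell\|\rho\|_\infty^{\g-1}F_n(r).
\end{equation*}
Gronwall's lemma gives \eqref{eq:moment} for $\int\rho F_n(r)$. As $n\to\infty$, $F_n(r)$ increases to $(1+r^2)^{p/2}-1$, and we conclude by monotone convergence.
\end{proof}

\section{Proof of Theorem \ref{teo:2d} and Theorem \ref{teo:3d}}\label{sec:proof}

\subsection{Preliminary Lemmas}
Since $\rho\nabla U=\nabla M-M\otimes v$, equation \eqref{eq:U} can be written as
\begin{equation}\label{eq:M}
\pt M-\dive(\A\nabla M)=\dive\mathcal F,\qquad\mathcal F=\frac{\mathcal Q(M)}\rho-(\rho^\g I,0),
\end{equation}
where $\mathcal Q$ is a quadratic map with constant coefficients. The symbol of $-\dive(\A\nabla\,\cdot)$ is
\begin{equation*}
\begin{pmatrix}\nu|\xi|^2I&\ell^{-1}(\kappa^2-\nu^2)|\xi|^2I\\-\ell\,\xi\otimes\xi&\nu|\xi|^2I\end{pmatrix}.
\end{equation*}
Its eigenvalues are $\nu|\xi|^2$ and $(\nu\pm\sqrt{\nu^2-\kappa^2})|\xi|^2$, whose real parts are at least $c|\xi|^2$. The fundamental solution on $\R^d$ is therefore the parabolic rescaling of a Schwartz function. The semigroup $\Gamma(t)$ on the torus thus satisfies
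\begin{equation}\label{eq:semigroup}
\|\nabla^k\Gamma(t)F\|_r\le Ct^{-\frac k2-\frac d2(\frac1q-\frac1r)}\|F\|_q,\qquad1\le q\le r\le\infty,\quad0<t\le T.
\end{equation}

\begin{lemma}\label{lem:smooth}
Suppose that, in an open subset of $(0,\infty)\times\T^d$, the density is locally bounded above and away from zero, and $M$ is locally in $L^\infty_tL^p_x$ with $p>d$. Then $(\rho,u)$ is $C^\infty$ in that set.
\end{lemma}

\begin{proof}
Assume that $M\in L^\infty_tL^q_x$ locally, with $q\ge p$, and let $\psi$ be a space-time cutoff. Then $\psi M$ solves the linear system in \eqref{eq:M} with a right side $\dive F_1+F_0$, where $F_0,F_1\in L^\infty_tL^{q/2}_x$. By Duhamel's formula and \eqref{eq:semigroup}, $\psi M\in L^\infty_tL^r_x$ whenever $r\ge q$ and $1/r>2/q-1/d$. Each step lowers $1/q$ by any amount less than $1/d-1/p$. After finitely many steps $M$ is locally bounded.

The same formula then gives $M\in L^\infty_tC^{s}_x$ locally, for all $s<1$. If $M\in L^\infty_tC^s_x$ locally, then the same holds for $\mathcal F$, because $\ell\nabla\rho$ is a component of $M$. Consequently $M\in L^\infty_tC^{s'}_x$ locally, for all $s'<s+1$. Hence all spatial derivatives of $\rho$ and $M$ are locally bounded. The equations give the time derivatives.
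\end{proof}

\begin{lemma}\label{lem:unique}
Let $p>d$, with $\nu,\kappa>0$ and $\g>1$ arbitrary. Two solutions on $[0,T]$ with the same data coincide if their densities are bounded above and away from zero and $M_1,M_2\in L^\infty(0,T;L^p)$.
\end{lemma}

\begin{proof}
The difference $\rho_1-\rho_2$ has mean zero, so $\|\rho_1-\rho_2\|_\infty\le C\|M_1-M_2\|_p$. Therefore $\|\mathcal F_1-\mathcal F_2\|_{p/2}\le C\|M_1-M_2\|_p$. By \eqref{eq:semigroup},
\begin{equation*}
\|(M_1-M_2)(t)\|_p\le C\int_0^t(t-s)^{-\frac12-\frac d{2p}}\|(M_1-M_2)(s)\|_p\,ds.
\end{equation*}
The kernel is integrable, so $M_1=M_2$, and then $\rho_1=\rho_2$.
\end{proof}

\subsection{Proof of Theorem \ref{teo:2d} and Theorem \ref{teo:3d}}
Existence is given by Theorem \ref{teo:LV}. Under the assumptions of either theorem we have $p_*>d$. By H\"older's inequality we may decrease $p$ in \eqref{eq:data} and assume that $d<p\le p_*$. Then $Y(0)<\infty$, and Proposition \ref{prop:moment} gives
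\begin{equation}\label{eq:Lp}
\rho^{1/p}U\in L^\infty_tL^p_x.
\end{equation}

\emph{Proof of (i) and (ii).} We have $\nabla\rho^{1/p}=\rho^{1/p}v/p$, as one sees by considering $(\rho^{1/p}-\eta)_+$ and letting $\eta\to0$. So $\rho^{1/p}\in L^\infty_tW^{1,p}_x$, and $\rho\in L^\infty_tC^{1-d/p}_x$. By \eqref{eq:bounds}, also $\rho\in C^{1/2}_tL^{3/2}_x$. Interpolation proves (i). Now \eqref{eq:Lp} implies $M\in L^\infty_tL^p_x$, and (ii) follows from Lemma \ref{lem:smooth}.

\emph{Proof of (iii).} By \eqref{eq:global}, there are times $s_j\in(j,j+1)$, outside all the null sets above, such that $\int\rho|\nabla U|^2(s_j)\to0$. Lemma \ref{lem:density} and Morrey's inequality show that the oscillation of $\rho^{1/4}(s_j)$ tends to zero. Hence $\rho(s_j)\to\bar\rho$ uniformly, and then $\|\nabla U(s_j)\|_2\to0$. Since $\int\rho(U-\bar U)=0$, the Sobolev-Poincar\'e inequality gives $\|U(s_j)-\bar U\|_6\to0$. As $p\le4$, it follows that $Y(s_j)\to0$.

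By \eqref{eq:moment} and \eqref{eq:global}, $Y(t)\le CY(s_j)$ for a.e. $t\in(j+1,j+2)$. Since $\|\nabla\rho^{1/p}\|_p^p\le CY$, the oscillation of $\rho^{1/p}(t)$ tends to zero as $t\to\infty$. This proves (iii).

\emph{Proof of (iv).} By (i), every weak solution has a positive first vacuum time. By Lemma \ref{lem:unique}, two weak solutions agree until the smaller of their vacuum times. The continuity of the densities forces these times to be equal.

\emph{Proof of (v).} We use a maximum principle of the kind introduced in \cite{GHL}. Let $\kappa=\nu$ and suppose that $T_0<\infty$. On $(0,T_0)$ the solution is smooth, and $h=\rho^{\g-1}$ is bounded by (i). Let $L=\pt+(u-\nu v)\cdot\nabla-\nu\Delta$. Then $Lw=-\g hv$ and $L\log\rho=-\dive w-\nu|v|^2$. Hence
\begin{align*}
L\left(\tfrac12|w|^2+h\right)&=-\nu|\nabla w|^2-\g h\,v\cdot w-(\g-1)h\dive w-\nu\g(\g-1)h|v|^2\\
&\le Ch\left(\tfrac12|w|^2+h\right).
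\end{align*}
It follows that $w$ is bounded on $[T_0/2,T_0)\times\T^d$.

The density is a positive solution of $\pt\rho=\dive(\nu\nabla\rho-\rho w)$. The parabolic Harnack inequality for equations with bounded coefficients \cite{ArS} gives
\begin{equation*}
\min\rho(t)\ge c\max\rho(t-T_0/8)\ge c\bar\rho,\qquad3T_0/4<t<T_0.
\end{equation*}
This contradicts $\min\rho(T_0)=0$. \qed

\section{Formation of Vacuum}\label{sec:vacuum}

In this section we prove Theorem \ref{teo:vacuum}. It is enough to treat $d=1$, since a one-dimensional solution gives a solution $(\rho(t,x_1),u(t,x_1)e_1)$ on $\T^d$. We may also assume that $\kappa=1$. Indeed, if $(\rho,u)$ solves \eqref{eq:qns} with coefficients $(\nu/\kappa,1)$, then $(\kappa^{2/(\g-1)}\rho(\kappa t,x),\kappa u(\kappa t,x))$ solves it with coefficients $(\nu,\kappa)$. From now on $0<\nu\le1/2$. We place the singular time at $t=0$ and write $\tau=-t$.

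\subsection{The complex formulation}
With $v=\partial_x\log\rho$ and $\mathcal D=\partial_x^2+v\partial_x$, smooth positive solutions satisfy
\begin{equation}\label{eq:1d}
v_t+uv_x=-\mathcal Du,\qquad u_t+uu_x=2\nu\mathcal Du+\mathcal Dv-\g\rho^{\g-1}v.
\end{equation}
Let
\begin{equation*}
\delta=\sqrt{1-\nu^2},\qquad a=\nu-i\delta,\qquad\lambda=2\nu/\delta,\qquad W=u+\bar av.
\end{equation*}
Then $v=\im W/\delta$ and $u=\re W-\nu v$. Since $a+\bar a=2\nu$ and $a\bar a=1$, system \eqref{eq:1d} is equivalent to
\begin{equation}\label{eq:W}
W_t+B(W)W_x-aW_{xx}=-\g\rho^{\g-1}v,\qquad B(W)=W-\lambda\im W.
\end{equation}
The map $B$ is linear over $\R$.

\subsection{The self-similar profile}
The function $W_*=\tau^{-1/2}P(x/\sqrt\tau)$ solves \eqref{eq:W} with zero right side if and only if
\begin{equation}\label{eq:profile}
aP''=\tfrac12(yP)'+B(P)P'.
\end{equation}

\begin{proposition}\label{prop:profile}
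There is $\nu_0>0$ such that, for $0<\nu\le\nu_0$, equation \eqref{eq:profile} has a smooth odd solution on $\R$ with
\begin{equation*}
|P^{(j)}(y)|\le C(1+|y|)^{-1-j}\quad(j=0,1,2),\qquad|P'(0)-2|\le C\nu.
\end{equation*}
\end{proposition}

\begin{proof}
In this proof all constants are independent of $\nu\in(0,1/2]$. We work on $[0,\infty)$, with the spaces $X_m$ of $C^2$ functions normed by
\begin{equation*}
\|F\|_{X_m}=\sum_{j=0}^2\sup_{y\ge0}(1+y)^{m+j}|F^{(j)}(y)|,\qquad m=1,2.
\end{equation*}
Let
\begin{equation*}
P_0(y)=-\frac{4ay}{y^2-2a},\qquad q(y)=\frac y2+P_0(y),\qquad\omega(y)=(y^2-2a)^2e^{-y^2/(4a)}.
\end{equation*}
We have $|y^2-2a|\asymp(1+y)^2$, so $\|P_0\|_{X_1}\le C$. Direct computations give
\begin{equation*}
aP_0'=\tfrac12yP_0+\tfrac12P_0^2+2a,\qquad P_0'(0)=2,\qquad a\omega'=-q\omega.
\end{equation*}
Therefore $P=P_0+h$ solves \eqref{eq:profile} if, for some $k\in\mathbb C$,
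\begin{equation}\label{eq:h}
ah'-qh=\mathcal G(h)+k,\qquad\mathcal G(h)=\tfrac12h^2+\lambda\int_y^\infty(\im P)P'\,ds.
\end{equation}

\emph{Step 1: the linear equation.} Since $\re(1/a)=\nu>0$, for bounded $F$ we may define
\begin{equation*}
\mathcal IF(y)=-\frac1{a\omega(y)}\int_y^\infty\omega F\,ds.
\end{equation*}
This function solves $ah'-qh=F$. We claim that
\begin{equation}\label{eq:I}
\|\mathcal IF\|_{X_1}\le C\|F\|_{X_2},\qquad\|\mathcal I1\|_{X_1}\le C.
\end{equation}
Fix $y_0\ge1$ such that $|q|\ge y/4$ for $y\ge y_0$. On $[y_0,\infty)$ we have $(1/q)^{(j)}=O(y^{-1-j})$, and an integration by parts gives
\begin{equation}\label{eq:ibp}
\mathcal IF=-\frac Fq+\mathcal I\big(a(F/q)'\big).
\end{equation}
Let $\|F\|_{X_2}\le1$, and put $F_1=a(F/q)'$ and $F_2=a(F_1/q)'$. Then $F_1=O(y^{-4})$, $F_1'=O(y^{-5})$ and $F_2=O(y^{-6})$. For $s\ge y\ge y_0$ we have $|\omega(s)/\omega(y)|\le C(s/y)^4$. Hence $\mathcal IF_2=O(y^{-5})$, and by \eqref{eq:ibp} also $h_1=\mathcal IF_1=O(y^{-5})$. The equation $ah_1'=qh_1+F_1$ and its derivative then give $h_1'=O(y^{-4})$ and $h_1''=O(y^{-3})$.

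Since $\mathcal IF=-F/q+h_1$, this proves the first bound of \eqref{eq:I} on $[y_0,\infty)$. The second bound on that interval follows from \eqref{eq:ibp}, because $a(1/q)'$ satisfies the $X_2$ estimates there. On $[0,y_0]$ both bounds follow from the differential equation.

A Gaussian integral gives $\int_0^\infty\omega=8a^2\sqrt{\pi a}$, so that $|\mathcal I1(0)|=2\sqrt\pi$. Thus the operator
\begin{equation*}
\mathcal SF=\mathcal IF-\frac{\mathcal IF(0)}{\mathcal I1(0)}\,\mathcal I1
\end{equation*}
is bounded from $X_2$ to $X_1$, uniformly in $\nu$. The function $h=\mathcal SF$ vanishes at the origin and solves $ah'-qh=F+k$ for a constant $k$.

\emph{Step 2: the fixed point.} If $\|h\|_{X_1},\|\tilde h\|_{X_1}\le r\le1$, then
\begin{equation*}
\|\mathcal G(h)\|_{X_2}\le C(r^2+\nu),\qquad\|\mathcal G(h)-\mathcal G(\tilde h)\|_{X_2}\le C(r+\nu)\|h-\tilde h\|_{X_1}.
\end{equation*}
Hence $\mathcal S\mathcal G$ is a contraction of the ball of radius $C_1\nu$ in $X_1$, if $C_1$ is large and $\nu$ is small. Its fixed point solves \eqref{eq:h} with $h(0)=0$. Then $P(0)=0$, and \eqref{eq:profile} gives $P''(0)=0$. The odd extension of $P$ is a $C^2$ solution of \eqref{eq:profile} on $\R$, and so it is smooth.
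\end{proof}

Let $\alpha=\re P'(0)-\frac\nu\delta\im P'(0)=2+O(\nu)$. We decrease $\nu_0$ so that $\alpha>1$, and we set $K_0=1/\nu_0$. From now on $\nu\le\nu_0$ is fixed, and constants may depend on $\nu$ and $\g$. We have
\begin{equation}\label{eq:Wstar}
|\partial_x^jW_*|\le C(|x|+\sqrt\tau)^{-1-j},\qquad j=0,1,2.
\end{equation}

\subsection{The linearized equation}
For $0<\theta<1/2$ and $0<T\le1$, let $\X$ and $\Y$ be the real Banach spaces of complex valued functions on $[-T,0)\times\R$ which are odd in $x$ and have finite norms
\begin{equation*}
\|z\|_\X=\operatorname*{ess\,sup}\left(\tau^{\frac12-\theta}|z|+\tau^{1-\theta}|z_x|\right),\qquad\|F\|_\Y=\operatorname*{ess\,sup}\tau^{\frac32-\theta}|F|.
\end{equation*}
The linearization around $W_*$ is
\begin{equation*}
\mathcal L_*z=z_t-az_{xx}+B(W_*)z_x+B(z)\partial_xW_* .
\end{equation*}

\begin{lemma}\label{lem:linear}
There are $\theta\in(0,1/2)$ and a bounded linear operator $\mathcal R:\Y\to\X$ such that $\mathcal L_*\mathcal RF=F$. Its norm is independent of $T$.
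\end{lemma}

\begin{proof}
By scaling we may take $T=1$. We extend $F$ by zero to $-4\le t<-1$. Let $\mathcal C$ be the real Banach space of bounded, continuous, odd functions from $\R$ to $\mathbb C$. The kernel of $e^{ta\partial_x^2}$ has $L^1$ norm $\nu^{-1/2}$, and its derivative has $L^1$ norm $Ct^{-1/2}$. By Duhamel's formula, the problem $\mathcal L_*z=F$, $z(-4)=\zeta\in\mathcal C$ has a solution on $[-4,-1]$, linear in $(\zeta,F)$, with
\begin{equation}\label{eq:cauchy}
\|z(t)\|_\infty+(t+4)^{1/2}\|z_x(t)\|_\infty\le C\big(\|\zeta\|_\infty+\|F\|_{L^\infty([-4,-1]\times\R)}\big).
\end{equation}
For $F=0$ define $S\zeta(x)=\frac12z(-1,x/2)$. Let $S_0$ be defined in the same way for the equation $z_t=az_{xx}$. Then $\|S_0^n\|\le\nu^{-1/2}2^{-n}$.

By \eqref{eq:Wstar} and \eqref{eq:cauchy}, the lower order terms of $\mathcal L_*z$ are bounded by
\begin{equation*}
C\|\zeta\|_\infty(t+4)^{-1/2}(1+|x|)^{-1}.
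\end{equation*}
So $(S-S_0)\zeta$ and its derivative are bounded by $C\|\zeta\|_\infty(1+|x|)^{-1}$, and $S-S_0$ is compact. By the analytic Fredholm theorem, the spectrum of the complexification of $S$ is discrete in $\{|\mu|>1/2\}$. Choose $r=4^{-\theta}\in(1/2,1)$ such that the circle $|\mu|=r$ does not meet it. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the inside and the outside of this circle. They preserve the real space $\mathcal C$. There are $r_-<r<r_+$ such that
\begin{equation*}
\|S^n\Pi_-\|\le Cr_-^n,\qquad\|S^{-n}\Pi_+\|\le Cr_+^{-n}\qquad(n\ge0),
\end{equation*}
where the inverse is taken on the range of $\Pi_+$.

Consider the rescaled functions
\begin{equation*}
z_n(t,x)=2^{-n}z(4^{-n}t,2^{-n}x),\qquad F_n(t,x)=8^{-n}F(4^{-n}t,2^{-n}x).
\end{equation*}
On $[-4,-1]$ we have $|F_n|\le r^n\|F\|_\Y$. We solve $\mathcal L_*z_n=F_n$ on this interval with data $z_n(-4)=\zeta_n$. These pieces form a solution of $\mathcal L_*z=F$ on $[-4,0)$ provided that
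\begin{equation*}
\zeta_{n+1}=S\zeta_n+g_n,\qquad n\ge0.
\end{equation*}
Here $g_n$ depends linearly on $F_n$, and $\|g_n\|_\infty\le Cr^n\|F\|_\Y$. We take
\begin{equation*}
\zeta_n=\sum_{j<n}S^{n-1-j}\Pi_-g_j-\sum_{j\ge n}S^{n-1-j}\Pi_+g_j.
\end{equation*}
This solves the recursion, and $\|\zeta_n\|_\infty\le Cr^n\|F\|_\Y$.

For $n\ge1$, the function $z_n$ solves its equation on $[-16,-1]$. The analogue of \eqref{eq:cauchy} on that interval gives $|z_n|+|\partial_xz_n|\le Cr^n\|F\|_\Y$ on $[-4,-1]$. This is the bound $\|z\|_\X\le C\|F\|_\Y$.
\end{proof}

\subsection{Proof of Theorem \ref{teo:vacuum}}
From now on $\X$ and $\Y$ denote the subspaces of $2\pi$-periodic functions, and we identify $\T$ with $[-\pi,\pi]$.

\emph{Step 1: localization.} Let $\chi\in C_c^\infty(-3,3)$ and $\chi_1\in C_c^\infty(-2,2)$ be real and even, with $\chi=1$ on $[-2,2]$ and $\chi_1=1$ on $[-1,1]$. Set $W_0=\chi W_*$. By \eqref{eq:Wstar}, the error
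\begin{equation*}
\mathcal E=\pt W_0+B(W_0)\partial_xW_0-a\partial_x^2W_0
\end{equation*}
is bounded, since it is supported in $2\le|x|\le3$. Let $\mathcal L$ be the operator $\mathcal L_*$ with $W_0$ in place of $W_*$. For $F\in\Y$ define
\begin{equation*}
\mathcal PF=\chi_1z_1+(1-\chi_1)z_2,\qquad z_1=\mathcal RF,\qquad z_2(t)=\int_{-T}^te^{(t-s)a\partial_x^2}F(s)\,ds.
\end{equation*}
Since $\theta<1/2$, the kernel estimates give $\|z_2\|_\X\le C\|F\|_\Y$. So $\mathcal P$ is bounded from $\Y$ to $\X$, uniformly in $T$. The difference $\mathcal L\mathcal PF-F$ is supported in $1\le|x|\le\pi$. There it is a combination of $z_1$, $z_2$, $\partial_xz_1$ and $\partial_xz_2$ with bounded coefficients. Hence
\begin{equation}\label{eq:parametrix}
\|\mathcal L\mathcal PF-F\|_\Y\le CT^{1/2}\|F\|_\Y.
\end{equation}

\emph{Step 2: the fixed point.} Choose a smooth positive function $\mathfrak c$ on $(0,\infty)$ which equals $\g r^{\g-1}$ for $r\le1$ and is constant for $r\ge2$. Then $\mathfrak c(r)$ and $r\mathfrak c'(r)$ are bounded. Fix a mass $m>0$. Given an odd periodic $W$, let $v=\im W/\delta$, and let $\rho$ be the even periodic function with
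\begin{equation*}
\partial_x\log\rho=v,\qquad\int_\T\rho=m.
\end{equation*}
The map $W\mapsto\log\rho$ is Lipschitz in the supremum norm, uniformly in $m$.

We solve \eqref{eq:W} with $\mathfrak c(\rho)$ in place of $\g\rho^{\g-1}$. We look for $W=W_0+z$ with $z=\mathcal PF$. The equation becomes
\begin{equation}\label{eq:fixed}
F=(F-\mathcal L\mathcal PF)-\mathcal E-B(z)z_x-\mathfrak c(\rho)v.
\end{equation}
Let $\|F\|_\Y\le1$. Then $|v|\le C\tau^{-1/2}$, and
\begin{equation*}
\|\mathcal E\|_\Y\le CT^{\frac32-\theta},\qquad\|B(z)z_x\|_\Y\le CT^\theta,\qquad\|\mathfrak c(\rho)v\|_\Y\le CT^{1-\theta}.
\end{equation*}
On the unit ball of $\Y$, the term $B(z)z_x$ has Lipschitz constant at most $CT^\theta$. For two elements $F,\tilde F$ of this ball,
\begin{equation*}
|\mathfrak c(\rho)v-\mathfrak c(\tilde\rho)\tilde v|\le C\tau^{-1/2}\|(z-\tilde z)(t)\|_\infty\le C\tau^{\theta-1}\|F-\tilde F\|_\Y.
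\end{equation*}
So the last term of \eqref{eq:fixed} has Lipschitz constant at most $CT^{1/2}$. By \eqref{eq:parametrix}, the right side of \eqref{eq:fixed} is a contraction of the unit ball for some small $T$ independent of $m$. We obtain a solution with
\begin{equation}\label{eq:z}
|z|\le C\tau^{\theta-\frac12},\qquad|z_x|\le C\tau^{\theta-1},
\end{equation}
where $C$ is independent of $m$. Since $W$ and $W_x$ are locally bounded, parabolic regularity shows that $W$ is smooth on $(-T,0)\times\T$.

\emph{Step 3: return to the QNS system.} Put $u=\re W-\nu v$. The first equation of \eqref{eq:1d} says that $\partial_x(\pt\log\rho+uv+u_x)=0$. Thus $\rho_t+(\rho u)_x=k(t)\rho$ for some function $k$. The mass is constant, so $k=0$. Hence $(\rho,u)$ solves \eqref{eq:qns} with a modified pressure whose derivative is $\mathfrak c$.

The energy of this system is nonincreasing. Its internal energy is nonnegative and equals $\rho^\g/(\g-1)$ for $\rho\le1$. At time $-T/2$ the function $W$ is bounded independently of $m$. So, for small $m$, both $\rho$ and the energy are at most $Cm$ at that time. It follows that
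\begin{equation*}
\|\rho(t)\|_\infty\le C\|\rrho(t)\|_{H^1}^2\le Cm\qquad\text{for }-T/2\le t<0.
\end{equation*}
We choose $m$ so that $Cm\le1$. Then $\mathfrak c(\rho)=\g\rho^{\g-1}$, and $(\rho,u)$ is a smooth positive solution of \eqref{eq:qns} on $[-T/2,0)\times\T$.

Since $u$ is odd, the continuity equation and \eqref{eq:z} give
\begin{equation*}
\pt\log\rho(t,0)=-u_x(t,0)=-\frac\alpha\tau+O(\tau^{\theta-1}).
\end{equation*}
Integrating in time, we find $\rho(t,0)\asymp\tau^\alpha$. Finally,
\begin{equation*}
\tau^{1/2}u(t,x)=\chi(x)\Big(\re P-\frac\nu\delta\im P\Big)(x/\sqrt\tau)+O(\tau^\theta).
\end{equation*}
The function in parentheses is bounded and has derivative $\alpha\ne0$ at the origin. Hence $\|u(t)\|_\infty\asymp\tau^{-1/2}$ as $\tau\to0$. A translation in time completes the proof. \qed

\end{document}
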